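\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm,enumerate,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sp}{\mathbb{S}_+}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Sep}{\mathrm{Sep}}
\newcommand{\sprod}[1]{\left\langle #1 \right\rangle}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{assumption}{Assumption}
\newtheorem{remark}{Remark}

\title{No small semidefinite programs for total-variation regularized problems in dimension two}
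\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A total-variation regularized problem over measures has a finite dimensional dual, in which a combination of the measurement functions must be bounded at every point. For Fourier measurements on the circle, this constraint is a small linear matrix inequality, and the problem can be solved without a grid. We prove that nothing similar exists from dimension two on, even approximately. On the two dimensional torus, already with cutoff frequency $2$, every semidefinite description of the constraint with relative error $\eps$ has size at least $c\,\eps^{-\gamma}$, where $c,\gamma>0$ are absolute. A regular grid has size $O(1/\eps)$, so it is optimal up to a polynomial. A power law also holds for Gaussian kernels and for all sufficiently rich families of smooth measurement functions. The same argument gives polynomial lower bounds for nonnegative forms in every case outside Hilbert's theorem, including ternary sextics, and for separable states in all dimensions where the partial transpose test is not exact.
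\end{abstract}

\section{Introduction}

Suppose that a Radon measure $\mu$ on a domain $\Omega$ is observed through $m$ numbers $(A\mu)_i=\int\rho_i\,d\mu$, possibly with noise. A standard estimate of $\mu$ from the data $b$ is a solution of
\begin{equation}\label{eq:primal}
\inf_{\mu}\; f_b(A\mu)+\|\mu\|_{TV},
\end{equation}
where $f_b$ is a convex data term. The dual problem maximizes $-f_b^*(-q)$ over
\begin{equation}\label{eq:Q}
\Q=\Big\{q\in\R^m:\ \Big|\sum_{i=1}^m q_i\rho_i(x)\Big|\le 1\ \text{ for all }x\in\Omega\Big\}.
\end{equation}
It has $m$ unknowns but infinitely many constraints.

Flinth and Weiss \cite{FW} showed that a large class of regularizers $\|Lu\|_{TV}$ leads to the same set $\Q$, and that these problems have $m$-sparse solutions. They computed exact solutions in two situations. If the $\rho_i$ are piecewise linear, $\Q$ is a polytope. If they are trigonometric polynomials in one variable, $\Q$ has a small semidefinite description, as in \cite{CFG,TBSR}. They left open the problem of finding general conditions on the $\rho_i$ under which such an approach works.

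The structure of the solutions is now understood in great generality \cite{Boyer,BC}. Their computation is not, even in the basic imaging situation of Fourier measurements in two variables. There, one uses hierarchies of semidefinite programs of growing size \cite{DGHL,Xu,Chi}. Scheiderer's work \cite{Sch} shows that exact descriptions cannot be expected. This alone has little computational meaning. For instance, a disc has no exact description by linear inequalities, yet $O(\log(1/\eps))$ of them, with auxiliary variables, approximate it within $\eps$ \cite{BTN}. The relevant question is therefore the following.
\begin{center}
\emph{Can $\Q$ be described by a semidefinite program whose size is polynomial\\ in the number of correct digits?}
\end{center}

\paragraph{Contributions and related works}

We show that the dimension of $\Omega$ decides the answer. It is positive for all analytic measurement functions on a compact interval or on the circle. It is negative in every dimension $d\ge2$, for Fourier measurements and for all sufficiently rich smooth families. In those cases the optimal size lies between two powers of $1/\eps$. The lower bound allows any number of auxiliary variables and arbitrary real coefficients, and is not tied to a particular hierarchy.

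The result also bears on convex algebraic geometry. Scheiderer \cite{Sch} proved that nonnegative forms have no exact semidefinite description outside Hilbert's cases, and Fawzi \cite{Faw} proved the analogue for separable states. We obtain a polynomial lower bound in $1/\eps$ in \emph{every} case of these two theorems.

The quantitative bounds that we know of are of two kinds. Some concern one fixed hierarchy \cite{BS,ZG}. The others apply to all semidefinite programs and stem from the work of Lee, Raghavendra and Steurer \cite{LRS}, but they need the dimension to grow. For example, Gharibian, Hecht and Rudolph \cite{GHR}, improving on \cite{HNW}, obtain the size $d^{\,c\min\{\eps^{-1/3},d^{\theta}\}}$ for separable states of large local dimension $d$, for any $\theta<2/7$. For fixed $d$, this stays bounded as $\eps\to0$. We have not found in the literature a bound that excludes polylogarithmic size for a fixed convex semialgebraic set.

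Our proof uses several known ideas. Semidefinite descriptions give matrix factorizations \cite{Yan,GPT}. As in \cite{Sch}, we test them on translated and rescaled copies of a polynomial that is not a sum of squares, here a variant of Stengle's sextic \cite{Ste}. As in \cite{LRS}, we turn an arbitrary factorization into sums of squares of low degree.

The new ingredient is the way we do this in the plane. Averaging a function along lines gains only half a derivative, which is far too little. We instead average over many nested scales, and measure the oscillation at each scale relative to the local mean. For a function with values in $r\times r$ positive semidefinite matrices, each change of reference costs only a power of $r$, and the gains multiply. This scheme is in the spirit of induction on scales in harmonic analysis \cite{BD}.

\section{Main results}

\subsection{Notation}

The space $\Omega$ is locally compact. The functions $\rho_1,\dots,\rho_m\in\calC_0(\Omega)$ are real and linearly independent, $\V$ is their span, and $\rho=(\rho_1,\dots,\rho_m)$. The polar $\Q^\circ$ of $\Q$ is the image under $A$ of the total-variation unit ball. We write $\T=\R/\mathbb Z$. The cone of real positive semidefinite $r\times r$ matrices is $\Sp^r$, and $\sprod{U,B}=\tr(UB)$. A \emph{mixture} of matrices is their average under a probability measure.

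A set $\calC\subseteq\R^m$ has a \emph{semidefinite description of size $r\ge 1$} if
\[
\calC=\{q:\ \exists z,\ M(q,z)\in\Sp^r,\ M'(q,z)=0\}
\]
for some affine maps $M$ and $M'$. Linear and second-order cone constraints can be included as diagonal blocks of $M$. We let $s(\eps)$ be the least size of a description of a set $\calC$ with
\begin{equation}\label{eq:sandwich}
\Q\subseteq\calC\subseteq(1+\eps)\Q\qquad\text{or}\qquad\Q^\circ\subseteq\calC\subseteq(1+\eps)\Q^\circ .
\end{equation}
The first case corresponds to dual formulations, and the second to primal (atomic norm) formulations. Throughout, $0<\eps\le1$.

For a family $\F$ of nonnegative functions on a set $X$, let $\rk_\eps(\F)$ be the least $r\ge1$ for which there are $U_f,B_x\in\Sp^r$ with
\[
|f(x)-\sprod{U_f,B_x}|\le\eps\qquad\text{for all }f\in\F,\ x\in X.
\]
No regularity or norm bound is imposed on these matrices. Finally, we set $\gamma=1/15000$.

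\subsection{Assumptions}

The lower bound holds under either of the following assumptions.

\begin{assumption}[Fourier measurements]\label{ass:fourier}
$\Omega=\T^d$ with $d\ge2$, and $\V$ contains the real trigonometric polynomials in $(x_1,x_2)$ with frequencies in $\{-2,\dots,2\}^2$.
\end{assumption}

\begin{assumption}[Smooth measurements]\label{ass:smooth}
$\Omega\subseteq\R^d$ is open with $d\ge2$, and the $\rho_i$ are of class $C^7$ near a point $x_0$. Moreover:
\begin{enumerate}[(a)]
\item Every polynomial of degree at most $6$ is the Taylor polynomial of order $6$ at $x_0$ of an element of $\V$.
\item Some $\eta_0\in\V$ satisfies $|\eta_0|<1$ on $\Omega\setminus\{x_0\}$ and
\[
c_0|x-x_0|^8\le1-\eta_0(x)\le C_0|x-x_0|^8
\]
near $x_0$, with $c_0,C_0>0$.
\end{enumerate}
\end{assumption}

Both assumptions remain true when measurement functions of the same regularity are added.

\subsection{Size of the semidefinite programs}

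\begin{theorem}\label{thm:main}
Under Assumption \ref{ass:fourier}, $s(\eps)\ge c\,\eps^{-\gamma}$ with an absolute constant $c>0$. Under Assumption \ref{ass:smooth}, $s(\eps)\ge c\,\eps^{-\gamma/8}$ with $c>0$ depending on $\rho$.
\end{theorem}

This should be compared with the following standard upper bounds.

\begin{proposition}\label{prop:upper}
If $\Omega$ is $\T$ or a compact interval and the $\rho_i$ are real analytic, then $s(\eps)=O(\log(2/\eps))$. If $\Omega$ is $\T^d$ or an open subset of $\R^d$ and the $\rho_i$ are of class $C^2$, then a regular grid gives $s(\eps)=O(\eps^{-d/2})$.
\end{proposition}

\begin{remark}
The theorem also applies to optimal values. The function $v(b)=\min\{\|\mu\|_{TV}:A\mu=b\}$ is the support function of $\Q$ and the gauge of $\Q^\circ$. Suppose that the value of a semidefinite program lies between $v(b)$ and $(1+\eps)v(b)$ for every $b$, with $\eps\le1/3$. If it maximizes $\sprod{q,b}$ over a fixed set, a dilate of that set satisfies \eqref{eq:sandwich} with $3\eps$. If it minimizes a fixed linear objective and $b$ enters the constraints affinely, the same is true of a sublevel set. In both cases its size is at least $s(3\eps)-1$.
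\end{remark}

All our lower bounds come from one statement about quartics on a quadric surface. Let $\calP$ be the set of polynomials $f(p,z)$ on $\R^2\times\R$ that
\begin{itemize}
\item are nonnegative on $\R^3$,
\item have total degree at most $4$ and degree at most $2$ in $z$,
\item have all their coefficients in $[-1,1]$.
\end{itemize}
For a quadratic form $\fq$ on $\R^2$, let $\calP_\fq$ be the family of functions $p\mapsto f(p,\fq(p))$ on $[-1,1]^2$, with $f\in\calP$. These are polynomials of degree at most $6$.

\begin{theorem}\label{thm:rank}
For every nonzero quadratic form $\fq$ there is $c>0$ such that $\rk_\eps(\calP_\fq)\ge c\,\eps^{-\gamma}$.
\end{theorem}

The proof of Theorem \ref{thm:main} has three steps. We describe them here, and give the details in Section \ref{sec:proofs}.

\paragraph{Step 1: factorization.}
Let $\F_\rho=\{1-\eta:\eta\in\V,\ \|\eta\|_\infty\le1\}$. By conic duality,
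\begin{equation}\label{eq:fact}
\rk_\eps(\F_\rho)\le s(\eps)+1.
\end{equation}
Under either assumption, $\F_\rho$ contains an exact or approximate copy of some $\calP_\fq$. This reduces Theorem \ref{thm:main} to Theorem \ref{thm:rank}.

\paragraph{Step 2: smoothing along a line.}
We test a factorization of size $r$ on the functions $S(x-a,\,y-\theta x-b)$, where
\begin{equation}\label{eq:S}
S(u,t)=t+(tu^2-t^2-1)^2 .
\end{equation}
We find a line $y=\theta x+b$ on which the factors $B(x,y+t)$, suitably averaged along the line, are very close to matrix polynomials in $t$. A positive semidefinite matrix polynomial in one variable is a square. This gives, up to small errors,
\[
S(x-a,t)=\|w_0+w_1t+w_2t^2\|^2,
\]
where the inner products of the vectors $w_j$, viewed as matrices indexed by $(a,x)$, have rank at most $r(r+1)/2$.

\paragraph{Step 3: a hidden identity matrix.}
Every such representation of $S(u,\cdot)$ with $u^2>2$ satisfies
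\[
\frac1{u^2+2}\le\|w_0-w_2\|^2\le\frac1{u^2-2}.
\]
Thus $\|w_0-w_2\|^2$ is a bump concentrated near $x=a$. Sampling it produces a large diagonally dominant matrix, which contradicts the rank bound.

\subsubsection{Example 1: super-resolution}

Let $\V$ consist of the trigonometric polynomials on $\T^d$ with frequencies $|k|_\infty\le f_c$, where $f_c\ge2$. For $d=1$, the set $\Q$ has an exact description of size $O(f_c)$. For every $d\ge2$,
\[
c\,\eps^{-\gamma}\le s(\eps)\le C(d,f_c)\,\eps^{-d/2}.
\]
The lower bound also holds for complex measures, since $\Q$ is a linear section of their dual constraint set.

\subsubsection{Example 2: deconvolution and rich families}

\begin{proposition}\label{prop:examples}
For $d\ge2$, Assumption \ref{ass:smooth} holds in the following cases.
\begin{enumerate}[(i)]
\item $\Omega=\R^d$ and the measurement functions are $e^{-|x-hk|^2/2}$, $k\in\{-3,\dots,3\}^d$, with $h>0$ small enough.
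\item $\rho_1,\dots,\rho_m$ is a long enough initial segment of a sequence whose span is dense in $\calC_0(\Omega)\cap C^8(\overline D)$, for the sum of the two norms. Here $\overline D\subset\Omega$ is a closed ball.
\end{enumerate}
\end{proposition}

In this sense, the obstruction appears in every smooth acquisition system that resolves enough detail.

\subsubsection{Example 3: polynomial moments and Hilbert's theorem}

Let $\V$ be the space of forms of degree $2k\ge2$ on the unit sphere of $\R^n$. Hilbert's cases are $n\le2$, $2k=2$ and $(n,2k)=(3,4)$. In these cases nonnegative forms are sums of squares, so $\Q$ has an exact description.

\begin{corollary}\label{cor:hilbert}
In all other cases, $s(\eps)\ge c\,\eps^{-\gamma}$ with $c>0$ absolute. The same bound holds for the size of any set of forms that contains the nonnegative ones, and whose elements of supremum norm at most $2$ are all $\ge-\eps$ on the sphere.
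\end{corollary}

\subsubsection{Example 4: separable states}

Let $\Sep(d_1,d_2)$ be the convex hull of the matrices $\phi\phi^*$, where $\phi$ ranges over the unit product vectors of $\mathbb C^{d_1}\otimes\mathbb C^{d_2}$ and $d_1,d_2\ge2$. If $d_1d_2\le6$, the partial transpose test describes it exactly \cite{HHH}.

\begin{corollary}\label{cor:sep}
If $d_1d_2>6$, there are $c,\gamma'>0$, depending on $(d_1,d_2)$, with the following property. Every set of Hermitian matrices that contains $\Sep(d_1,d_2)$ and lies within distance $\eps$ of it needs a semidefinite description of size at least $c\,\eps^{-\gamma'}$.
\end{corollary}

\subsubsection{Uncovered cases}

Our bounds concern one program that serves all data $b$. They do not apply to methods that rebuild the program for each $b$, such as exchange algorithms, which converge linearly under non-degeneracy conditions \cite{FGW}. They also do not prevent a small relaxation from being exact for particular data. We do not treat the cutoff $f_c=1$, nor the total variation of the gradient.

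\section{Proofs}\label{sec:proofs}

In Sections \ref{sec:smoothing} to \ref{sec:bump}, $r$ is an integer larger than an absolute constant $r_0$, and $C$ and $O(\cdot)$ denote absolute constants. We fix
\begin{equation}\label{eq:param}
\begin{gathered}
n=125,\qquad \ell=r^4,\qquad \sigma=r^{-9},\qquad \lambda=r^{-29},\\
T=r^{11},\qquad W=\ell^2T=r^{19},\qquad Y=r^{3630}.
\end{gathered}
\end{equation}
We also fix $\psi\in C_c^\infty((-1,1))$ with $\int\psi=1$ and $\int s^j\psi(s)\,ds=0$ for $1\le j<n$. We set $K(s)=T^{-1}\psi(s/T)$, and $x_k=10k+2$ for $1\le k\le r^2$.

\subsection{Smoothing along a line}\label{sec:smoothing}

The following lemma is the core of the paper. Its error term is measured relative to a local mean of $B$, and no bound on the size of $B$ enters the estimate.

\begin{lemma}\label{lem:smooth}
Let $B:\R^2\to\Sp^r$ be a bounded Borel map, $4Y$-periodic in its second variable. There are $|\theta|\le r^{3625}$, $|b|\le Y$ and $I\subseteq\{1,\dots,r^2\}$ with $|I|\ge\frac34r^2$ such that the following holds. For each $k\in I$ there are a bounded Borel map $G:\R\to\Sp^r$ and a matrix $N\in\Sp^r$ such that:
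\begin{enumerate}[(i)]
\item $G(t)$ is a mixture of matrices $B(x,y)$ with $|x-x_k|\le\sigma$ and $|y-\theta x-b-t|\le3\sigma$;
\item $N$ is a mixture of matrices $B(x,y)$ with $|x-x_k|\le\sigma$ and $|y-\theta x-b|\le400W$;
\item $\pm(G-K*G)(t)\preceq r^{-82}N$ for $|t|\le T$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $N\in\Sp^r$ with Moore--Penrose inverse $N^+$, put $\sprod{X,X'}_N=\tr(N^+XN^+X')$, and let $\|\cdot\|_N$ be the associated seminorm on symmetric matrices. We use three elementary facts:
\begin{itemize}
\item If the range of $X$ lies in that of $N$, then $\pm X\preceq\|X\|_NN$.
\item If $0\preceq X\preceq MN$, then $\|X\|_N\le\sqrt r\,M$.
\item If $N'\preceq MN$ and the range of $X$ lies in that of $N'$, then $\|X\|_N\le M\|X\|_{N'}$.
\end{itemize}

\medskip\noindent\textbf{The construction.}
Let $\omega_1,\dots,\omega_n$ be independent random variables with a fixed smooth density $g$ supported in $[-1,1]$. For $0\le j\le n$, set
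\[
d_j=\frac{\sigma\lambda^{n-j}}{2\ell},\qquad
\theta_j=\sum_{i=1}^j\frac{\omega_iW}{\ell d_i},\qquad
R_j=(2n-2j+1)W,\qquad
M_j=(4r)^j\frac{(2n+2)W}{\sigma}.
\]
A \emph{node of level $j$} is a point $v=(x,y)$, with $y$ taken modulo $4Y$. For $j\ge1$, its \emph{children} are the nodes of level $j-1$
\[
v_i=(x+id_j,\ y+\theta_{j-1}id_j),\qquad 1\le i\le\ell .
\]
We attach a matrix $N_j(v)$ to each node. We declare some nodes \emph{good}, and attach to them a function $G_j(v;\cdot)$. We write $E_j=G_j-K*G_j$, the convolution acting on the last variable.

All nodes of level $0$ are good. Here $N_0(v)$ is the mean of $B(x,y+s)$ over $|s|\le(2n+2)W$, and $G_0(v;t)$ is the mean of $B(x,y+t+s)$ over $|s|\le\sigma$.

For $j\ge1$, let
\[
N_j(v)=\frac1\ell\sum_{i=1}^\ell N_{j-1}(v_i),\qquad
\J=\{i:\ v_i\text{ is good and }N_{j-1}(v_i)\preceq4rN_j(v)\}.
\]
If $|\J|<\ell/2$, the node $v$ is not good. Otherwise we set
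\begin{equation}\label{eq:Gj}
G_j(v;t)=\frac1{|\J|}\sum_{i\in\J}G_{j-1}\big(v_i;\ t+\omega_jiW/\ell\big),
\end{equation}
and call $v$ good when
\begin{equation}\label{eq:good}
\frac1W\int_{-R_j}^{R_j}\|E_j(v;t)\|^2_{N_j(v)}\,dt\le C_j\,rM_j^2\,\ell^{-j}.
\end{equation}
The absolute constants $C_j$ are chosen below. All these objects are Borel functions of $(v,\omega_1,\dots,\omega_j)$. The children, the set $\J$ and the matrix $N_j(v)$ do not depend on $\omega_j$.

The shifts in \eqref{eq:Gj} are at most $W$, and $R_{j-1}=R_j+2W$. By induction,
\begin{equation}\label{eq:sup}
0\preceq G_j(v;t)\preceq M_jN_j(v)\qquad\text{for }|t|\le R_j+T.
\end{equation}
Hence $\|E_j(v;t)\|_{N_j(v)}\le C\sqrt r\,M_j$ for $|t|\le R_j$. In particular, \eqref{eq:good} holds at level $0$ for a suitable $C_0$.

\medskip\noindent\textbf{The gain at one level.}
Fix $v$ and $\omega_1,\dots,\omega_{j-1}$, and suppose that $|\J|\ge\ell/2$. Write $N=N_j(v)$. For $i\in\J$, write $G^i=G_{j-1}(v_i;\cdot)$ and $E^i=G^i-K*G^i$. Let $\chi$ be a fixed smooth function with values in $[0,1]$, equal to $1$ on $[-R_j/W,R_j/W]$ and vanishing at distance $1$ or more from this interval.

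The expectation over $\omega_j$ of the left side of \eqref{eq:good} is at most $|\J|^{-2}\sum_{i,i'\in\J}I_{ii'}$, where
\[
I_{ii'}=\frac1W\iint\chi(t/W)\,g(\omega)\sprod{E^i(t+\omega iW/\ell),\,E^{i'}(t+\omega i'W/\ell)}_Ndt\,d\omega .
\]
Each $v_i$ with $i\in\J$ is good and satisfies $N_{j-1}(v_i)\preceq4rN$. Therefore
\[
I_{ii}\le(4r)^2C_{j-1}rM_{j-1}^2\ell^{1-j}=C_{j-1}rM_j^2\ell^{1-j}.
\]

For $i\ne i'$, substitute $s=t+\omega iW/\ell$. Put $\nu=(i'-i)W/\ell$ and $h_s(\omega)=\chi(s/W-\omega i/\ell)g(\omega)$. Then
\[
I_{ii'}=\frac1W\int_{-R_{j-1}}^{R_{j-1}}\sprod{E^i(s),\ \int h_s(\omega)E^{i'}(s+\nu\omega)\,d\omega}_Nds .
\]
Moving the convolution onto $h_s$, the inner integral becomes
\[
\int G^{i'}(s+\nu\omega)\Big[h_s(\omega)-\int K(s')\,h_s(\omega+s'/\nu)\,ds'\Big]d\omega .
\]
The $n$-th derivative of $h_s$ is bounded by an absolute constant, and $T/|\nu|\le1/\ell$. Taylor's formula and the vanishing moments of $\psi$ show that the bracket is $O(\ell^{-n})$. It vanishes unless $|\omega|\le2$ and $|s+\nu\omega|\le R_{j-1}+T$. By \eqref{eq:sup} for the children, we get
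\[
|I_{ii'}|\le CrM_j^2\ell^{-n}.
\]

Since $j\le n$, the expectation is at most $(2C_{j-1}+C)\,rM_j^2\ell^{-j}$. We choose $C_j=4^{n+2}(2C_{j-1}+C)$. By Markov's inequality, \eqref{eq:good} then fails with conditional probability at most $4^{-n-2}$.

\medskip\noindent\textbf{Most nodes are good.}
Let $y$ be uniform modulo $4Y$ and independent of the $\omega_i$. Let $\pi_j$ be the supremum over $x$ of the probability that $(x,y)$ is not good at level $j$.

The second coordinate of each child is again uniform and independent of the $\omega_i$. So the probability that more than $\ell/4$ children are not good is at most $4\pi_{j-1}$. Moreover,
\[
\sum_{i=1}^\ell\tr\big(N_j(v)^+N_{j-1}(v_i)\big)=\ell\,\mathrm{rank}\,N_j(v)\le\ell r .
\]
At most $\ell/4$ of these traces exceed $4r$, and all other children satisfy $N_{j-1}(v_i)\preceq4rN_j(v)$. It follows that $\pi_j\le4\pi_{j-1}+4^{-n-2}$. Since $\pi_0=0$, we obtain $\pi_n\le1/48$.

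Now take $\theta=\theta_n$, and let $b$ be uniform on $[-2Y,2Y)$ and independent of the $\omega_i$. Consider the nodes $v^k=(x_k,b+\theta x_k)$ of level $n$. The expected proportion of them that are not good is at most $1/48$. Given $|b|\le Y$, it is at most $1/24$. We fix an outcome with $|b|\le Y$ for which the set $I=\{k:v^k\text{ is good}\}$ has at least $\frac34r^2$ elements. Note that
\[
|\theta|\le4\lambda^{1-n}W/\sigma=4r^{3624}.
\]

\medskip\noindent\textbf{Conclusion.}
Let $k\in I$. Unfolding \eqref{eq:Gj} shows that $G_n(v^k;t)$ is a mixture of matrices $B(x,y)$ with
\[
x=x_k+\sum_{j=1}^ni_jd_j,\qquad y-\theta x-b=t+s+\sum_{j=1}^n(\theta_j-\theta)\,i_jd_j,
\]
where $1\le i_j\le\ell$ and $|s|\le\sigma$. We have $\sum_j\ell d_j\le\sigma$ and $|\theta_j-\theta|\ell d_j\le2\lambda W$. The last sum is thus at most $2n\lambda W\le\sigma$ in absolute value. If $G(t)$ is the mean of $G_n(v^k;t+s')$ over $|s'|\le\sigma$, then (i) holds.

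The matrix $N=N_n(v^k)$ unfolds in the same way, with $t=0$, with $\theta_{j-1}$ in place of $\theta_j$, and with $|s|\le(2n+2)W$. This gives $|y-\theta x-b|\le(3n+3)W$, hence (ii).

Finally, for $|t|\le T$, the Cauchy--Schwarz inequality and \eqref{eq:good} give
\[
\|(G-K*G)(t)\|_N\le C(W/\sigma)^{1/2}\sqrt r\,M_n\ell^{-n/2}=O\big(r^{14+\frac12+28-n}\big)\le r^{-82}.
\]
By \eqref{eq:sup}, the range of this matrix lies in that of $N$. This proves (iii).
\end{proof}

\subsection{From smoothness to squares}

We use the matrix Fej\'er--Riesz theorem in the following form. A real symmetric $r\times r$ matrix polynomial of degree at most $2e$, positive semidefinite on $\R$, equals $\Phi(t)\Phi(t)^T$ for a real $r\times2r$ matrix polynomial $\Phi$ of degree at most $e$. This follows from the Hermitian version \cite[Theorem 1.1]{Zal} by taking real and imaginary parts.

\begin{lemma}\label{lem:square}
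Let $G$ and $N$ be as in Lemma \ref{lem:smooth}, and let $D=\frac1T\int_{-2T}^{2T}G(s)\,ds$. There is a real matrix polynomial $\Phi(t)=\sum_{j=0}^3\Phi_jt^j$ such that $\Phi_3\Phi_3^T\preceq CT^{-6}D$ and
\[
0\preceq\Phi(t)\Phi(t)^T-G(t)\preceq C(t/T)^6D+2r^{-82}N\qquad\text{for }|t|\le T.
\]
\end{lemma}

\begin{proof}
Let $\Gamma=K*G$ and $c_\psi=\max_{j\le6}\|\psi^{(j)}\|_\infty$. Since $G\succeq0$, we have $\pm T^j\Gamma^{(j)}(t)\preceq c_\psi D$ for $|t|\le T$ and $j\le6$. Put
\[
P(t)=\sum_{j=0}^5\frac{\Gamma^{(j)}(0)}{j!}t^j+3c_\psi(t/T)^6D+r^{-82}N.
\]
For $|t|\le T$, Taylor's formula and Lemma \ref{lem:smooth}(iii) give
\[
0\preceq P(t)-G(t)\preceq4c_\psi(t/T)^6D+2r^{-82}N .
\]
For $|t|\ge T$, the sum in $P(t)$ is $\succeq-3c_\psi(t/T)^6D$, because $\sum_j1/j!<3$. So $P$ is positive semidefinite on $\R$, and $P=\Phi\Phi^T$ with $\Phi$ of degree at most $3$. The coefficient of $t^6$ is $\Phi_3\Phi_3^T=3c_\psi T^{-6}D$.
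\end{proof}

\subsection{The rank argument}\label{sec:bump}

\begin{proposition}\label{prop:core}
Let $B$ be as in Lemma \ref{lem:smooth}. There is no family $U_{a,\theta,b}\in\Sp^r$, indexed by $0\le a\le10r^2$, $|\theta|\le r^{3625}$ and $|b|\le Y$, such that
\begin{equation}\label{eq:hyp}
\big|\sprod{U_{a,\theta,b},B(x,y)}-S(x-a,\,y-\theta x-b)\big|\le r^{-5}
\end{equation}
whenever $0\le x\le11r^2$ and $|y-\theta x-b|\le400W$.
\end{proposition}

\begin{proof}
Suppose that such a family exists, and take $\theta,b,I$ from Lemma \ref{lem:smooth}. Fix $k,k'\in I$. Let $G,N,D,\Phi$ be the objects attached to $k$ by Lemmas \ref{lem:smooth} and \ref{lem:square}. Put
\[
U=U_{10k',\theta,b},\qquad u=x_k-10k'=10(k-k')+2 .
\]
Then $2\le|u|\le10r^2$. The polynomial $t^2-u^2t+1$ has two real roots $t_-<t_+$, and
\begin{equation}\label{eq:roots}
t_+t_-=1,\qquad(\sqrt{t_+}\pm\sqrt{t_-})^2=u^2\pm2,\qquad\frac{1}{100r^4}\le t_\pm\le100r^4 .
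\end{equation}

If $|u'-u|\le\sigma$ and $|t'-t_\pm|\le3\sigma$, then $t'u'^2-t'^2-1=O(r^6\sigma)=O(r^{-3})$. Hence $S(u',t')=t_\pm+O(r^{-6})$. By \eqref{eq:hyp} and Lemma \ref{lem:smooth}(i),
\[
\sprod{U,G(t_\pm)}=t_\pm+O(r^{-5})=t_\pm\big(1+O(1/r)\big).
\]
Since $u^2\le T$, the same hypothesis gives $\sprod{U,D}=O(T^4)$ and $\sprod{U,N}=O(W^4)=O(r^{76})$.

Let $w_j=U^{1/2}\Phi_j$, and let $\|\cdot\|$ be the Frobenius norm. The error terms in Lemma \ref{lem:square} satisfy
\[
(t_\pm/T)^6\sprod{U,D}=O(t_\pm r^{-2}),\qquad r^{-82}\sprod{U,N}=O(r^{-6})=O(t_\pm r^{-2}).
\]
In particular, $\|w_3t_\pm^3\|^2=O(t_\pm r^{-2})$. The quadratic polynomial $w(t)=w_0+w_1t+w_2t^2$ therefore satisfies
\begin{equation}\label{eq:w}
\|w(t_\pm)\|=\sqrt{t_\pm}\,\big(1+O(1/r)\big).
\end{equation}
Because $t_+t_-=1$, we have the identity
\[
(t_+-t_-)(w_0-w_2)=t_+w(t_-)-t_-w(t_+).
\]
By \eqref{eq:w}, the two terms on the right have norms $\sqrt{t_+}$ and $\sqrt{t_-}$, up to factors $1+O(1/r)$.

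Set $Z_{k'k}=\|w_0-w_2\|^2$. The triangle inequality and \eqref{eq:roots} give $Z_{k'k}\le(1+O(1/r))/(u^2-2)$. If $k\ne k'$, then $u^2-2\ge62(k-k')^2$. If $k=k'$, then $u=2$, and the reverse triangle inequality gives $Z_{kk}\ge\frac16-O(1/r)$. Hence, for large $r$,
\[
Z_{kk}\ge\frac17,\qquad 0\le Z_{k'k}\le\frac1{31(k-k')^2}\quad(k\ne k').
\]
As $\pi^2/93<1/7$, the matrix $Z$ is strictly diagonally dominant. Its rank is thus $|I|\ge\frac34r^2$.

On the other hand,
\[
Z_{k'k}=\sprod{U,(\Phi_0-\Phi_2)(\Phi_0-\Phi_2)^T},
\]
where $U$ depends only on $k'$ and $\Phi$ depends only on $k$. So $Z$ has rank at most $r(r+1)/2<\frac34r^2$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rank}]
We first lift $S$ to the quartic
\[
H(u,t,v)=t+(tv-t^2-1)^2+(v-u^2)^2,
\]
which satisfies $H(u,t,u^2)=S(u,t)$. It is nonnegative on $\R^3$. This is clear for $t\ge0$, so let $t=-s^2$ with $s>0$. If $v\le-s$, the last square is at least $s^2$. If $v>-s$, then
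\[
1+t^2-tv>1+s^4-s^3=s+(1-s)(1-s^3)\ge s,
\]
so the first square is at least $s^2$.

From now on, constants and the threshold $r_0$ may depend on $\fq$. Only points $p$ in the unit disc will be used. Rotating $p$ and multiplying $z$ by a nonzero constant changes the coefficient bound in $\calP$ by a constant factor. We may therefore assume that $\fq(p)=p_1^2+\beta p_1p_2+\beta'p_2^2$, at the cost of a constant factor in $\eps$.

Suppose that $r\ge r_0$, $\eps\le r^{-15000}$ and $\rk_\eps(\calP_\fq)\le r$. Padding with zeros, we get a factorization of size exactly $r$. The functions in $\calP_\fq$ are uniformly Lipschitz. We replace $B_p$ by its value at a nearest point of a finite $\eps$-net. The map $p\mapsto B_p$ is then Borel and bounded, and the error is $O(\eps)$.

Let $\delta=r^{-3}$ and $\tau=r^{-3710}$. For $0\le x\le11r^2$ and $-2Y\le y<2Y$, set $p=(\delta x,\tau y)$ and $B(x,y)=B_p$. Extend $B$ periodically in $y$, and by zero for the other values of $x$. On this box, $|p|\le1$ and $\fq(p)/\delta^2=x^2+O(r^{-75})$.

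For $(a,\theta,b)$ as in Proposition \ref{prop:core}, define
\[
f(p,z)=H\Big(\frac{p_1}\delta-a,\ \ \frac{p_2}\tau-\frac{\theta p_1}\delta-b,\ \ \frac z{\delta^2}-\frac{2ap_1}\delta+a^2\Big).
\]
The three affine functions have coefficients at most $1/\tau$ in absolute value. So $f/\Lambda\in\calP$ for some $\Lambda=O(\tau^{-4})$. Let $U_{a,\theta,b}=\Lambda U_{f/\Lambda}$.

A point with $0\le x\le11r^2$ and $|y-\theta x-b|\le400W$ lies in the box. With $u=x-a$ and $t=y-\theta x-b$, it satisfies
\[
f(p,\fq(p))=H\big(u,t,u^2+O(r^{-75})\big)=S(u,t)+O(W^3r^{-75}).
\]
The left side of \eqref{eq:hyp} is then $O(\eps\tau^{-4})+O(r^{-18})\le r^{-5}$. This contradicts Proposition \ref{prop:core}.

We have shown that $\max\{\rk_\eps(\calP_\fq),r_0\}>\eps^{-\gamma}$. Hence $\rk_\eps(\calP_\fq)\ge\eps^{-\gamma}/r_0$.
\end{proof}

\subsection{Application to the measurement functions}

The next lemma is standard \cite{Yan,GPT}. We include the short proof.

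\begin{lemma}\label{lem:fact}
Let $\calC\ne\emptyset$ have a semidefinite description of size $r$. There are matrices $U_q\in\Sp^{r+1}$ for $q\in\calC$, and $B_\xi\in\Sp^{r+1}$ for each affine function $\xi\ge0$ on $\calC$, such that $\xi(q)=\sprod{U_q,B_\xi}$.
\end{lemma}

\begin{proof}
Let $\mathcal S$ be the set of feasible pairs $(q,z)$, and let $\mathcal A$ be its affine hull. The kernel of $M$ at a relative interior point of $\mathcal S$ is contained in the kernel of $M$ at every point of $\mathcal A$. After restricting $M$ to its orthogonal complement, $\mathcal S$ is defined in $\mathcal A$ by a strictly feasible matrix inequality.

Conic duality gives $\xi(q)=\sprod{M(q,z),B}+\beta$ on $\mathcal A$, with $B\succeq0$ and $\beta\ge0$. Choose one feasible $z$ for each $q$, and take $U_q=\mathrm{diag}(M(q,z),1)$ and $B_\xi=\mathrm{diag}(B,\beta)$, padded with zeros if needed.
\end{proof}

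\begin{proof}[Proof of Theorem \ref{thm:main}]
In the first case of \eqref{eq:sandwich}, apply Lemma \ref{lem:fact} to the functions $q\mapsto1+\eps-\sprod{q,\rho(x)}$ at the points $q\in\Q$. In the second case, apply it to the functions $b\mapsto1+\eps-\sprod{q,b}$, $q\in\Q$, at the points $b=\rho(x)$. This proves \eqref{eq:fact}.

\medskip\noindent\textbf{Fourier measurements.}
Take $\fq(p)=p_1p_2$. For $f\in\calP$, the polynomial $f(p,p_1p_2)$ has degree at most $4$ in each variable, and $f$ has at most $35$ monomials. With $p_i=\tan(\pi x_i)$, the function
\[
g(x)=\tfrac1{35}\cos^4(\pi x_1)\cos^4(\pi x_2)\,f(p,p_1p_2)
\]
extends to a trigonometric polynomial with frequencies in $\{-2,\dots,2\}^2$, and $0\le g\le1$. Since $1\in\V$, we have $g\in\F_\rho$.

For $p\in[-1,1]^2$, the factor in front of $f$ is at least $1/560$. Dividing $B_x$ by this factor gives $\rk_{560\eps}(\calP_\fq)\le\rk_\eps(\F_\rho)$. Theorem \ref{thm:rank} concludes this case.

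\medskip\noindent\textbf{Smooth measurements.}
Take $x_0=0$ and $\fq(p)=p_1^2$. For $f\in\calP$, let $F(p)=f(p,p_1^2)$. For small $L>0$, put
\[
F_L(x)=L^6F(x_1/L,x_2/L)+L|x|^6 .
\]
This polynomial has degree at most $6$, and its coefficients are bounded uniformly in $f$ and $L$. By Assumption \ref{ass:smooth}(a), there is $g\in\V$ with $\|g\|_\infty\le C_1$ and $|g-F_L|\le C_1|x|^7$ on a fixed ball around $0$. We take the ball so small that $\eta_0\ge0$ on it and the inequalities in (b) hold there.

Let $\eta=\eta_0-\kappa Lg$, where $\kappa>0$ is a small constant. On the ball,
\[
1-\eta\ge c_0|x|^8-C_1\kappa L|x|^7+\kappa L^2|x|^6\ge0
\]
as soon as $\kappa\le4c_0/C_1^2$. Outside the ball, $|\eta_0|$ is bounded away from $1$. So $\|\eta\|_\infty\le1$ for $\kappa$ small enough, independently of $f$ and $L$.

At the point $x=(Lp,0,\dots,0)$ with $p\in[-1,1]^2$, we have
\[
\frac{1-\eta(x)}{\kappa L^7}=F(p)+O(L).
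\]
A factorization of $\F_\rho$ with error $\eps$ thus gives one of $\calP_\fq$ with error $O(L+\eps L^{-7})$. For small $\eps$, we choose $L=\eps^{1/8}$ and apply Theorem \ref{thm:rank}. The remaining values of $\eps$ are covered by decreasing $c$.
\end{proof}

\subsection{Remaining proofs}

\begin{proof}[Proof of Proposition \ref{prop:upper}]
In dimension one, analyticity gives algebraic or trigonometric polynomials $\tilde\rho_i$ of degree $O(\log(2/\eps))$ such that
\[
\Big\|\sum q_i(\rho_i-\tilde\rho_i)\Big\|_\infty\le\frac\eps3\Big\|\sum q_i\rho_i\Big\|_\infty\qquad\text{for all }q .
\]
The set $\{q:\|\sum q_i\tilde\rho_i\|_\infty\le1+\eps/3\}$ satisfies \eqref{eq:sandwich}. By the Fej\'er--Riesz and Markov--Luk\'acs theorems, it has a description of size linear in the degree.

In the second case, every nonzero $\eta\in\V$ attains its maximum modulus in a fixed compact set, at a point where its gradient vanishes. On a grid of mesh $h$ covering this set, the maximum of $|\eta|$ is at least $(1-Ch^2)\|\eta\|_\infty$. It suffices to take $h$ of order $\sqrt\eps$.
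\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:examples}]
(i) Here $\V$ is a tensor power of the univariate space $\V_h$ spanned by $e^{-x^2/2}e^{hkx}$, $|k|\le3$. The Wronskian of these seven functions does not vanish, which gives (a).

Let $\eta_h\in\V_h$ be the function with the same Taylor polynomial of order $6$ at $0$ as the constant $1$. It is even, so $1-\eta_h=O(x^8)$. It equals $e^{-x^2/2}$ times a cubic polynomial in $2(\cosh(hx)-1)/h^2$, whose coefficients converge as $h\to0$. Hence $\eta_h$ tends to
\[
e^{-x^2/2}\big(1+x^2/2+x^4/8+x^6/48\big),
\]
uniformly on $\R$ and locally with all derivatives. This limit lies in $(0,1)$ for $x\ne0$, and equals $1-x^8/384+O(x^{10})$ near $0$. So $\eta_h$ satisfies (b) in one variable for small $h$, and $\eta_0(x)=\prod_j\eta_h(x_j)$ satisfies it in $\R^d$.

(ii) Let $x_0$ be the centre of $D$. By density, some initial segment realizes all Taylor polynomials of order $7$ at $x_0$. This gives (a).

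Choose a smooth compactly supported $\eta^*$ equal to $1-|x-x_0|^8$ near $x_0$, with $|\eta^*|<1$ on $\Omega\setminus\{x_0\}$. Approximate it in the span of a longer segment, and correct the Taylor polynomial of order $7$ using the first segment. The error is then small uniformly on $\Omega$, and is at most $\frac12|x-x_0|^8$ on $D$. This gives (b).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:hilbert}]
Outside Hilbert's cases, either $n\ge3$ and $2k\ge6$, or $n\ge4$ and $2k\ge4$. For $f\in\calP$, consider respectively the forms
\[
\tfrac1{35}|x|^{2k-6}\,x_3^6\,f\Big(\frac{x_1}{x_3},\frac{x_2}{x_3},\frac{x_1^2}{x_3^2}\Big),\qquad
\tfrac1{35}|x|^{2k-4}\,x_4^4\,f\Big(\frac{x_1}{x_4},\frac{x_2}{x_4},\frac{x_3}{x_4}\Big).
\]
They take values in $[0,1]$ on the sphere. At the unit vectors proportional to $(p,1,0,\dots,0)$, respectively $(p,p_1^2,1,0,\dots,0)$, they equal $f(p,p_1^2)$ times a weight that does not depend on $f$ and is at least $1/945$. So Theorem \ref{thm:rank} and \eqref{eq:fact} give the first claim.

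For the second claim, we may assume $\eps\le1/2$. Let $\calC$ be the set in question, with a description of size $r$. It is convex and contains $0$. Consider its section
\[
\calC'=\{g\in\calC:\ |x|^{2k}-g\in\calC\},
\]
which has a description of size $2r$ and contains the forms above. It also contains the constant $1/2$. If some $g\in\calC'$ had $\|g-\frac12\|_\infty>\frac32$, the segment from $1/2$ to $g$ would contain an element $g'$ with $\|g'-\frac12\|_\infty=\frac32$. Then $g'$ and $1-g'$ would have norm at most $2$, and one of them would take the value $-1$, which is excluded.

So all elements of $\calC'$ have norm at most $2$, and the affine functions $g\mapsto g(x)+\eps$ are nonnegative on $\calC'$. Lemma \ref{lem:fact} and Theorem \ref{thm:rank} give $2r+1\ge c\,\eps^{-\gamma}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sep}]
We may assume $d_1\le d_2$. Then $d_1>i$ and $d_2>j$ for $(i,j)=(1,3)$ or $(i,j)=(2,2)$. For $\zeta\in\mathbb C$, let
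\[
\phi(\zeta)=(1,\zeta,\dots,\zeta^i)\otimes(1,\zeta,\dots,\zeta^j),
\]
padded with zeros. These vectors span the five dimensional space $\mathcal H$ of $(i+1)\times(j+1)$ Hankel matrices. The product vectors in $\mathcal H$ are the Hankel matrices of rank one. They are the multiples of the $\phi(\zeta)$ and their limits.

Let $\mathcal L$ be the space of Hermitian matrices with range in $\mathcal H$. By the above, $\Sep\cap\mathcal L$ is the closed convex hull of the matrices $\phi(\zeta)\phi(\zeta)^*/|\phi(\zeta)|^2$.

Take $\fq(p)=|p|^2$ and $\zeta=p_1+\mathrm ip_2$. For $f\in\calP$, the function $f(p,|p|^2)$ has degree at most $4$ in each of $\zeta$ and $\bar\zeta$. It can therefore be written as $\phi(\zeta)^*X_f\phi(\zeta)$, with $X_f$ Hermitian and bounded uniformly in $f$. The functional $\varrho\mapsto\tr(X_f\varrho)$ is nonnegative on $\Sep\cap\mathcal L$.

On a large closed ball of $\mathcal L$, the distances to $\Sep\cap\mathcal L$ and to $\Sep$ are continuous semialgebraic functions with the same zeros. By the \L ojasiewicz inequality \cite[Corollary 2.6.7]{BCR}, the first is at most $C$ times the $\alpha$-th power of the second, for some $\alpha>0$.

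Let $\calC$ be an approximation of $\Sep$ with a description of size $r$. Then $\calC\cap\mathcal L$ has a description of size $r$, and $\tr(X_f\varrho)+C'\eps^\alpha\ge0$ on it. Apply Lemma \ref{lem:fact} at the points $\phi(\zeta)\phi(\zeta)^*/|\phi(\zeta)|^2$, and multiply by $|\phi(\zeta)|^2$, which is bounded for $p\in[-1,1]^2$. This gives $\rk_{C''\eps^\alpha}(\calP_\fq)\le r+1$. The result follows with $\gamma'=\alpha\gamma$.
\end{proof}

\section{Conclusion \& Outlook}

For smooth and sufficiently rich measurements, solving \eqref{eq:primal} through one small semidefinite program is possible only in dimension one. In dimension two and higher, the size of any such program grows like a power of $1/\eps$, as does the size of a grid. Hence no fixed semidefinite formulation improves on the grid-based linear programs studied in \cite{FW} by more than a polynomial. To reach high accuracy with semidefinite programs of polylogarithmic size, one must adapt them to the data or restrict the data.

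Our exponent $\gamma$ is very small, and the bound says nothing at practical accuracies. Most of the loss comes from the wide separation between the $125$ scales in Lemma \ref{lem:smooth}. Finding the true exponent in the plane is open. It would also be interesting to know whether the total variation of the gradient, whose dual constraint ranges over sets instead of points, obeys a similar lower bound.

\end{document}
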